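\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{im}

\title{\sffamily\bfseries A Kohno--Drinfeld theorem for the rational qKZ equations of arbitrary quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

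\begin{document}
\maketitle

\begin{abstract}
We compute the monodromy of the rational quantum Knizhnik--Zamolodchikov equation defined by the Maulik--Okounkov $R$-matrix of an arbitrary quiver. For generic parameters, we prove that its connection matrix is the K-theoretic $R$-matrix of the same quiver, at a slope fixed by the argument of the twist. Loops and multiple edges are allowed, so the result covers the instanton $R$-matrix and all quivers of affine or wild type.

The proof passes through a larger family of $R$-matrices, attached to symmetric quivers. For these we solve the equation by Mellin--Barnes integrals, and show that the inverse of the period matrix is an entire function of the equivariant parameters.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theorem of Kohno and Drinfeld \cite{Koh87,Dri90} expresses the monodromy of the Knizhnik--Zamolodchikov connection through the $R$-matrix of a quantum group. The difference version of this connection, the qKZ equation, is itself built from an $R$-matrix. It has been expected since the work of Frenkel and Reshetikhin \cite{FR92} that its monodromy is trigonometric when that $R$-matrix is rational, and elliptic when it is trigonometric.

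Our subject is the rational case, for an \emph{arbitrary quiver}. Maulik and Okounkov \cite{MO19} attach to a quiver rational $R$-matrices $R(u)$, acting on tensor products $H(w')\otimes H(w'')$ of equivariant cohomology groups of Nakajima varieties. The qKZ equation reads
\begin{equation}\label{intro1}
 \Phi(u+1)=Z\,R(u)\,\Phi(u),
\end{equation}
where the twist $Z$ is a diagonal operator depending on K\"ahler parameters $z$. In quantum cohomology it is the equation of the shift operators. It has two canonical solutions, normalised in the right and left half-planes. Their ratio is the \emph{connection matrix} of Birkhoff \cite{Bir11}, which plays the role of the monodromy.

For $\mathfrak{sl}_2$ the connection matrix was identified with a trigonometric $R$-matrix by Tarasov and Varchenko \cite{TV97}, who paired rational and trigonometric weight functions by hypergeometric integrals. They later used such integrals for cotangent bundles of partial flag varieties \cite{TV19}. Gautam and Toledano Laredo \cite{GTL17} proved the analogous statement for the abelian part of the $R$-matrix of any simple Lie algebra.

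For general quivers, the passage from trigonometric to elliptic $R$-matrices is due to Aganagic and Okounkov \cite{AO21}. The additive equation \eqref{intro1} is irregular at infinity, and we know of no computation of its connection matrix for a general quiver, or even for the quiver with one loop. The natural candidates are the K-theoretic $R$-matrices of Okounkov and Smirnov \cite{OS22}, which depend on a slope.

We prove that these are the answer. There are isomorphisms $\cG_w$ from equivariant K-theory to equivariant cohomology such that, for all $w'$ and $w''$, the connection matrix is
\begin{equation}
 C(u)=(\cG_{w'}\otimes \cG_{w''})\,\wh R(u)\,(\cG_{w'}\otimes \cG_{w''})^{-1},
\end{equation}
with $\wh R$ the K-theoretic $R$-matrix of slope $-\arg z/2\pi$ (Theorem \ref{main}). We assume that the equivariant parameters are generic and that this slope lies on no wall.

The main obstacle is the integration contour. The integrand for a Nakajima variety involves gamma functions with parameters $t$, $\hbar-t$ and $-\hbar$. These add up to zero, so they cannot all have positive real part, which is what the straight contour requires. We therefore make them independent. In that setting the method of \cite{TV97} applies, and gives a period matrix which may have poles at the values we need. The key step is to show that its \emph{inverse} is entire (Theorem \ref{entire}). On the Nakajima locus this inverse factors through the dual of the cohomology of the quiver variety, and its image is the K-theory.

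\begin{center}***\end{center}

Section \ref{s2} sets up the two kinds of $R$-matrices and the canonical solutions.

In Section \ref{s3} we construct rational and trigonometric $R$-matrices for a symmetric quiver from shuffle products. We also prove the injectivity statement on which all our inductions rest.

In Section \ref{s4} we solve the corresponding qKZ equation and continue the inverse period matrix to all values of the parameters.

Section \ref{s5} returns to Nakajima varieties and proves the main theorem. Appendix \ref{app} constructs the canonical solutions, with their dependence on parameters.

\section{Quiver varieties and the qKZ equation}\label{s2}

\subsection{Cohomology and K-theory}\label{HK}

Let $Q$ be a finite quiver with vertex set $I$. For $v,w\in\ZZ_{\ge0}^I$ put
\[
\Rep(v,w)=\bigoplus_{e:i\to j}\Hom(V_i,V_j)\oplus\bigoplus_i\Hom(W_i,V_i),\qquad \dim V_i=v_i,\quad \dim W_i=w_i .
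\]
The Nakajima variety $\cM(v,w)$ is the quotient by $GL_v=\prod GL(V_i)$ of the stable part of the moment map fibre $\mu^{-1}(0)\subset T^*\Rep(v,w)$.

A torus $T$ acts with additive weight $t_e$ on the arrow $e$ and $\hbar-t_e$ on its dual. It acts with weights $\hbar/2\mp\zeta_{i,k}$ on the $k$th framing map at $i$ and on its dual. By a \emph{framing} $w$ we mean the dimension vector together with the numbers $\zeta_{i,k}$. We write $w(u)$ for the result of adding $u$ to every $\zeta_{i,k}$, and $w'+w''$ for the union of two framings. \emph{Generic} means outside a countable union of proper analytic subsets of the space of equivariant parameters.

We fix once and for all $s\in\CC^I$ such that
\begin{equation}\label{gen}
 \re(s\cdot d)\notin\ZZ\qquad\text{for all }d\in\ZZ^I\setminus\{0\},
\end{equation}
and put $z^d=e^{2\pi\ii\, s\cdot d}$. Thus $z^d\notin\RR_{>0}$ for $d\ne0$.

Let $H(v,w)$ be $H^*_T(\cM(v,w))$, with the equivariant parameters specialised to complex numbers. Let $K(v,w)$ be $K_T(\cM(v,w))$, with each weight $\lambda$ specialised to $e^{2\pi\ii\lambda}$, multiplied formally by $\bigotimes_i(\det V_i)^{s_i+n_i/2}$. Here $\bigotimes_i(\det V_i)^{n_i}$ is the determinant of a polarisation, up to a character. Replacing $s$ by $-s$ gives a space $K^\vee(v,w)$. Omitting $v$ means taking the direct sum over $v$.

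For a class $N$ with Chern roots $\lambda$, set
\[
 e(N)=\prod\lambda,\qquad \wh e(N)=\prod[\lambda],\qquad [\lambda]:=\frac{\sin\pi\lambda}{\pi}.
\]
We pair $K(v,w)$ with $K^\vee(v,w)$ by the localised Euler characteristic, rescaled so that normal bundles contribute $1/\wh e$ to the localisation formula.

We use the following standard consequences of the resolution of the diagonal of $\cM(v,w)$ by tautological bundles; see \cite[\S7.3]{Nak01} and \cite{MN18}. For generic parameters, $H(v,w)$ and $K(v,w)$ are spanned by tautological classes and have the same finite dimension. The pairing above and the localised intersection pairing on $H(v,w)$ are perfect.

\subsection{Stable envelopes and \texorpdfstring{$R$}{R}-matrices}\label{stab}

Let $w=w'(u)+w''$. The fixed components of the circle with parameter $u$ are $F=\cM(v',w')\times\cM(v'',w'')$, where $v'+v''=v$. The normal bundle of $F$ is $N_+\oplus N_-$, with $N_\pm$ of weight $\pm u$. The stable envelopes
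\[
 S_\pm:H(w')\otimes H(w'')\to H(w),\qquad \wh S_\pm:K(w')\otimes K(w'')\to K(w)
\]
are characterised as follows \cite[\S3]{MO19}, \cite[\S9]{Oko17}. The envelope of a class $\theta$ on $F$ is supported on the full attracting set of $F$ in the directions $N_\pm$. Its restriction to $F$ is $(-1)^{v'\cdot v''}e(N_\mp)\theta$, respectively $(-1)^{v'\cdot v''}\wh e(N_\mp)\theta$. Its restriction to another component $F_1$ has degree in $u$ less than $\frac12\operatorname{codim}F_1$. In K-theory, $e^{2\pi\ii\nu u}$ is assigned the degree $2|\re\nu|$.

Stable envelopes with opposite chambers and slopes are dual \cite[Proposition 1]{OS22}:
\begin{equation}\label{dual}
 (\wh S_\pm\theta,\ \wh S^\vee_\mp\theta^\vee)=(\theta,\theta^\vee).
\end{equation}

Let $Z,\sigma,\gamma$ act on the summand attached to $F$ by the scalars $z^{v'}$, $(-1)^{\rk N_+}$ and $\hbar\rk N_+$. The $R$-matrices are defined by
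\begin{equation}\label{Rgeo}
 S_-=S_+\,\sigma\,R(u),\qquad \wh S_+=\wh S_-\,\sigma\,\wh R(u).
\end{equation}
Then $R(u)$ is the $R$-matrix of \cite{MO19}. The operator $Z^{-u}\wh R(u)Z^u$ is rational in $e^{2\pi\ii u}$ and is the $R$-matrix of \cite{OS22} of slope $\bigotimes(\det V_i)^{-\re s_i}$. Both identifications hold up to conjugation by the diagonal constants which reflect the choice of normalisation.

It will be convenient to work on the dual space $H^*$, with the transpose $R^t$. Nothing is lost: if $H^*$ is identified with $H$ by the pairing $(-1)^{\frac12\dim\cM}\int$, the cohomological form of \eqref{dual} gives $R^t=R$.

\subsection{Canonical solutions}

Let $V=\bigoplus_dV_d$ be a finite-dimensional $\ZZ^I$-graded space, on which $Z$ acts by $z^d$ and $\gamma$ by scalars $\gamma_d$. Let $A(u)=1+r/u+O(u^{-2})$ be a rational $\End V$-valued function such that the diagonal blocks of $r$ are the scalars $\gamma_d$. Writing $\Phi(u)=\Psi(u)Z^u$ turns $\Phi(u+1)=ZA(u)\Phi(u)$ into
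\begin{equation}\label{qkz}
 \Psi(u+1)=Z\,A(u)\,\Psi(u)\,Z^{-1}.
\end{equation}
The next statement is a form of Birkhoff's theorem, proved in Appendix \ref{app}.

\begin{proposition}\label{birk}
\textup{(a)} Equation \eqref{qkz} has meromorphic solutions $\Psi_\pm$, holomorphic for $\pm\re u\ge0$ and $|u|\ge\rho$, such that $\Psi_\pm(u)(\pm u)^{-\gamma}\to1$ as $u\to\infty$ there. If $A$ depends holomorphically on parameters near $u=\infty$, so do $\Psi_\pm$, and $\rho$ is locally uniform.

\textup{(b)} Let $U$ be another graded space, on which $Z$ and $\gamma$ act by the same scalars. Let $Y$ be a $\Hom(U,V)$-valued solution, holomorphic for $\pm\re u>0$ and $|u|$ large. If $Y(u)(\pm u)^{-\gamma}$ tends there to a graded map $Y_0$, then $Y=\Psi_\pm Y_0$.
\end{proposition}

The \emph{connection matrix} is $C(u)=\Psi_-(u)^{-1}\Psi_+(u)$. We always take $A=R^t$, with the total degree $v$ fixed and the grading given by $v'$. That $R^t$ has the required expansion follows from Propositions \ref{iso} and \ref{wf} below.

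\section{Shuffle \texorpdfstring{$R$}{R}-matrices for symmetric quivers}\label{s3}

\subsection{Spaces of weight functions}

In this section and the next we consider a quiver with vertex set $I$ and $q_{ij}=q_{ji}$ arrows from $i$ to $j$. Each arrow $e$ carries an arbitrary parameter $t_e\in\CC$. A framing $w$ consists of $w_i$ arbitrary pairs $(\alpha_{i,k},\beta_{i,k})\in\CC^2$ for each $i$. In $w(u)$ these are replaced by $(\alpha_{i,k}-u,\beta_{i,k}+u)$.

Given $v$, let $X=\bigsqcup_i X_i$ with $|X_i|=v_i$, and take variables $x_a$, $a\in X$. The group $\mathfrak S_v=\prod_i\mathfrak S(X_i)$, of order $v!$, permutes them. Let $\cW(v,w)$ be the following collection of affine forms:
\begin{itemize}
\item $x_b-x_a+t_e$, for each arrow $e:i\to j$ and distinct $a\in X_i$, $b\in X_j$;
\item $x_a+\alpha_{i,k}$ and $\beta_{i,k}-x_a$, for $a\in X_i$;
\item $x_b-x_a$ with multiplicity $-1$, for distinct $a,b\in X_i$.
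\end{itemize}
Symbols such as $e(\cW)$, $\wh e(\cW)$ and $\Gamma(\cW)$ denote products over a collection, with multiplicities as exponents. For disjoint $A,B\subset X$, write $A_i=A\cap X_i$ and put
\[
 c(A,B)=\sum_{i,j}(q_{ij}-\delta_{ij})|A_i||B_j|,\qquad w[A]=\sum_iw_i|A_i|,\qquad \eta(A)=c(A,X\setminus A)+w[A].
\]

For a rational function, $\deg_y$ is the usual degree in $y$. For a ratio of exponential sums it is the least $D$ for which the function is $O(e^{\pi D|y|})$ as $y\to\pm\ii\infty$, the other variables being generic. Thus $y^{\pm1}$ and $[y]^{\pm1}$ have degree $\pm1$. With $1_A$ the indicator vector of $A$, consider the conditions
\begin{equation}\label{window}
 \deg_y f(x+y1_A)<\eta(A)\qquad\text{for all }\varnothing\ne A\subset X .
\end{equation}

Let $P(v,w)$ be the space of $\mathfrak S_v$-invariant polynomials obeying \eqref{window}. Let $\wh P(v,w)$ be the space of $\mathfrak S_v$-invariant finite sums of exponentials $e^{2\pi\ii\, m\cdot x}$ obeying \eqref{window}, where
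\[
 m_a\in s_i+\tfrac12\eta(\{a\})+\ZZ\qquad(a\in X_i).
\]
For such sums \eqref{window} says that $2|\re m\cdot1_A|<\eta(A)$ for every exponent that occurs. Since $\sum_{a\in A}\eta(\{a\})\equiv\eta(A)$ modulo $2$, we have, for $A$ of dimension vector $d$,
\begin{equation}\label{quasi}
 F(x+1_A)=(-1)^{\eta(A)}z^{d}F(x),\qquad F\in\wh P(v,w).
\end{equation}
Both spaces are finite-dimensional, do not depend on $t,\alpha,\beta$, and equal $\CC$ for $v=0$. The inequalities for $\wh P$ are those of the windows of \cite{HLS20}. Spaces like $P$ were related to symmetric quivers in \cite{RRT22}.

\subsection{Shuffle products}

Let $w=w'(u)+w''$, and let $A\subset X$ have dimension vector $v'$. Substitute $x_a=x'_a+u$ for $a\in A$ and $x_b=x''_b$ for $b\notin A$. Then
\[
 \cW(v,w)=\cW(v',w')+\cW(v'',w'')+\cN_++\cN_-,
\]
where $\cN_\pm$ consists of the forms in which $u$ has coefficient $\pm1$. Each of $\cN_\pm$ has total multiplicity
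\[
 N(A)=c(A,X\setminus A)+w''[A]+w'[X\setminus A].
\]
By the symmetry of the quiver, the sum of all forms in $\cN_++\cN_-$ is a constant $\gamma$. We regard $\gamma$, $\sigma=(-1)^{N(A)}$ and $Z=z^{v'}$ as diagonal operators on tensor products. For $f'\in P(v',w')$ and $f''\in P(v'',w'')$, define a function of $x$ by
\begin{equation}\label{shuffle}
 m_\pm(f'\otimes f'')=\sum_{A}f'(x')\,f''(x'')\,e(\cN_\mp),
\end{equation}
where $A$ runs over the subsets of dimension vector $v'$. Define $\wh m_\pm$ on $\wh P(w')\otimes\wh P(w'')$ in the same way, using $\wh e$.

\begin{proposition}\label{deg}
\textup{(a)} The maps $m_\pm$ and $\wh m_\pm$ take values in $P(w)$ and $\wh P(w)$.

\textup{(b)} Substitute $x\mapsto x+u1_B$ in the term indexed by $A$. If $A\neq B$, the result has degree in $u$ less than $N(B)$. In the rational case the degree is at most $N(B)-2$ if $A\ne B$ have the same dimension vector.
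\end{proposition}

\begin{proof}
Multiplying the sum by the Vandermonde product of the $x_a-x_b$, respectively of the $[x_a-x_b]$, within each $X_i$, gives an antisymmetric polynomial or exponential sum. So the denominators cancel. Counting the factors that contain $x_a$ shows that the exponents lie in the required coset.

Put $E_1=A\cap B$, $E_2=A\setminus B$, $E_3=B\setminus A$, $E_4=X\setminus(A\cup B)$ and $c_{kl}=c(E_k,E_l)$. Then $c(B,X\setminus B)=c_{12}+c_{34}+c_{14}+c_{23}$.

Under $x\mapsto x+y1_B$ with $u$ fixed, the three factors of \eqref{shuffle} have degrees in $y$ at most
\[
 c_{12}+w'[E_1],\qquad c_{34}+w''[E_3],\qquad c_{14}+c_{23}+w''[E_1]+w'[E_3].
\]
These add up to $\eta(B)$. The first bound is strict if $E_1\ne\varnothing$, and the second if $E_3\neq\varnothing$. This proves (a).

Under $x\mapsto x+u1_B$, the arguments of $f'$ in $E_2$ move by $-u$ and those of $f''$ in $E_3$ move by $u$. The degrees in $u$ are at most
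\[
 c_{12}+w'[E_2],\qquad c_{34}+w''[E_3],\qquad c_{14}+c_{23}+w''[E_1]+w'[E_4].
\]
These add up to $N(B)$. The first bound is strict if $E_2\ne\varnothing$, and the second if $E_3\neq\varnothing$. This proves (b).
\end{proof}

\subsection{The \texorpdfstring{$R$}{R}-matrices}

\begin{proposition}\label{iso}
We have $\dim P(v,w)=\dim\wh P(v,w)$. In each total degree, $m_\pm$ are bijective for large $u$ and $\wh m_\pm$ are bijective for large $u\in\ii\RR$, uniformly on compact sets of parameters. The operators defined by
\begin{equation}\label{Rsh}
 m_-=m_+\,\sigma\,R(u),\qquad \wh m_+=\wh m_-\,\sigma\,\wh R(u)
\end{equation}
are respectively rational and meromorphic in $u$. Moreover $R(u)=1+r/u+O(u^{-2})$, and the diagonal blocks of $r$ are the scalars $\gamma$.
\end{proposition}

\begin{proof}
\emph{Injectivity.} Choose one subset $B$ of each dimension vector. Substitute $x\mapsto x+u1_B$ in $m_\pm f$, divide by the factor $e(\cN_\mp)$ belonging to $B$, and let $u\to\infty$. By Proposition \ref{deg}(b) we recover the corresponding component of $f$. Evaluating at finitely many generic points $x$ gives injectivity for large $u$, locally uniformly in the parameters. The same argument applies to $\wh m_\pm$. It does not use \eqref{gen}.

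\emph{Dimensions.} Define $P^{\rm ab}(X,w)$ and $\wh P^{\rm ab}(X,w)$ by dropping the $\mathfrak S_v$-invariance and replacing $q_{ij}-\delta_{ij}$ by $q_{ij}$. These are the spaces of a quiver with vertex set $X$ and dimension vector $(1,\dots,1)$. Multiplication by the Vandermonde product identifies $P(v,w)$ and $\wh P(v,w)$ with their antisymmetric parts.

For these spaces $\eta(A)$ is the number of edges leaving $A$ in the graph on $X\sqcup\{\infty\}$ in which $a\in X_i$ is joined to each other $b\in X_j$ by $q_{ij}$ edges, and to $\infty$ by $w_i$ edges. Let $\tau(X,w)$ be the number of spanning trees of this graph.

The space $P^{\rm ab}$ is the common kernel of the operators $\partial_A^{\eta(A)}$, where $\partial_A=\sum_{a\in A}\partial/\partial x_a$. It is thus dual to the quotient of a polynomial ring by these powers of linear forms. That quotient has dimension $\tau(X,w)$ by \cite[Theorem 3.1]{PS04}.

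The real parts of the exponents of $\wh P^{\rm ab}$ are the points of a translate of $\ZZ^X$ in the centred zonotope of the graph. This zonotope is tiled by unimodular parallelepipeds, one for each spanning tree \cite{She74}. Their facets lie in hyperplanes $m\cdot1_A\in\frac12\eta(A)+\ZZ$, which our translate avoids by \eqref{gen}. Each tile therefore contains one point, and $\dim\wh P^{\rm ab}=\tau(X,w)$.

An element of $\wh P^{\rm ab}$ is killed by a monic polynomial of degree $\eta(A)$ in $\partial_A$. Hence its lowest Taylor term lies in $P^{\rm ab}$, as in \cite{HR11}. The dimensions being equal, $P^{\rm ab}$ is the associated graded of $\wh P^{\rm ab}$. They are thus isomorphic $\mathfrak S_v$-modules, which proves the first claim.

Next, $\tau(X,w'+w'')=\sum_A\tau(A,w')\,\tau(X\setminus A,w'')$: given a tree, let $A$ be the set of vertices whose path to $\infty$ ends with an edge of $w'$. The equivariant injection
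\[
 m_+:\bigoplus_{A\subset X}P^{\rm ab}(A,w')\otimes P^{\rm ab}(X\setminus A,w'')\longrightarrow P^{\rm ab}(X,w)
\]
is therefore bijective. Taking antisymmetric parts, we see that the source and target of our original maps $m_\pm$ have the same dimension. The same then holds for $\wh m_\pm$.

\emph{Expansion.} Let $\varrho_u$ send $g\in P(v,w)$ to the family of polynomials $u^{-N(B)}g(x+u1_B)$. By Proposition \ref{deg}(b), $\varrho_um_+\sigma$ and $\varrho_um_-$ are polynomials in $1/u$ and the parameters, with constant term the inclusion of $P(w')\otimes P(w'')$. So $R(u)=1+r/u+O(u^{-2})$, holomorphically in the parameters.

Up to $O(u^{-2})$, the diagonal blocks of these two maps are multiplication by $\prod_{\lambda\in\cN_-}(-\lambda/u)$ and by $\prod_{\lambda\in\cN_+}(\lambda/u)$. The second minus the first is $\gamma/u+O(u^{-2})$, which gives the diagonal blocks of $r$.
\end{proof}

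Applying \eqref{quasi} to the first factor of \eqref{shuffle}, and counting the framing factors that contain $u$, we find
\begin{equation}\label{per}
 \wh m_\pm(u+1)=(-1)^{v\cdot w'}\,\wh m_\pm(u)\,Z^{-1},\qquad\text{hence}\qquad \wh R(u+1)=Z\wh R(u)Z^{-1}.
\end{equation}

\subsection{Reduction to lower degrees}

Let $\omega_i$ be the framing consisting of a single pair $(\alpha,\beta)$ at the vertex $i$. For $F\in\wh P(v,w)$ with $v\ne0$, consider
\[
 \wh R(u)(1\otimes F)\in\bigoplus_d\wh P(d,\omega_i)\otimes\wh P(v-d,w).
\]
Put $|v|=\sum v_i$. Call the component $d$ \emph{inner} if $|v|\ge2$ and $d\ne0,v$, or if $|v|=1$ and $d=v$. Let $\Theta(F)$ be the collection of the inner components, for all $i\in I$, regarded as functions of $u$.

\begin{proposition}\label{prim}
If $\alpha+\beta\notin\ZZ$, then $\Theta$ is injective, for all values of the other parameters.
\end{proposition}

\begin{proof}
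Suppose $\Theta(F)=0$, and let $p(x)=\prod_j\prod_{b\in X_j}\prod_k[x_b+\alpha_{j,k}]$. Then \eqref{Rsh} takes the form
\[
 F(x)\prod_{b\in X_i}[x_b+\alpha-u]=F''_u(x)\prod_{b\in X_i}[\beta+u-x_b]+F'_u(x)\,p(x).
\]
Here $F'_u$ and $F''_u$ are entire in $x$ and meromorphic in $u$, with poles that do not depend on $x$. Choose $a\in X_i$ and put $u=x_a-\beta$. This gives
\begin{equation}\label{div}
 F(x)\prod_{b\in X_i}[x_b-x_a+\alpha+\beta]=F'_{x_a-\beta}(x)\,p(x).
\end{equation}
If $|v|=1$, then $F'_u=0$, and so $F=0$.

Let $|v|\ge2$. Any pole of $F/p$ lies along a hyperplane $x_b=\text{const}$. Use \eqref{div} with some $a\ne b$, and with $i$ such that $a\in X_i$. At a generic point of the hyperplane the product on the left is nonzero and $F'_{x_a-\beta}$ is holomorphic. So $F/p$ is entire.

Now restrict to a line $x=x^0+y1_X$. By \eqref{window}, $F$ becomes an exponential times a polynomial in $e^{2\pi\ii y}$ of degree less than $\eta(X)=v\cdot w$. But $p$ has $v\cdot w$ zeros modulo $\ZZ$ on this line, counted with multiplicity. Hence $F=0$.
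\end{proof}

\section{Hypergeometric solutions}\label{s4}

\subsection{The pairing}

Call the parameters \emph{positive} if all $t_e$, $\alpha_{i,k}$ and $\beta_{i,k}$ have positive real part. In that case define $G_w:\wh P(v,w)\to P(v,w)^*$ by
\begin{equation}\label{pairing}
 (G_wF)(f)=\langle F,f\rangle=\int_{(\ii\RR)^X}F(x)f(x)\,d\nu(x),\qquad d\nu=\frac{\Gamma(\cW(v,w))}{v!}\prod_a\frac{dx_a}{2\pi\ii}.
\end{equation}
This generalises the pairing of \cite{TV97}.

Convergence follows from \eqref{window}, as in the grade restriction rule of \cite{HoR13}. Indeed, put $x=\ii y$. By Stirling's formula the density is at most a power of $1+|y|$ times $e^{-\pi h(y)}$, where
\[
 h(y)=\sum_{\{a,b\}}c(\{a\},\{b\})|y_a-y_b|+\sum_aw[\{a\}]\,|y_a|=\int_0^\infty\big(\eta(A^+_\ell)+\eta(A^-_\ell)\big)\,d\ell
\]
and $A^\pm_\ell=\{a:\pm y_a>\ell\}$. Since $y=\int_0^\infty(1_{A^+_\ell}-1_{A^-_\ell})\,d\ell$, there is $\varepsilon>0$ such that
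\begin{equation}\label{decay}
 h(y)-2|\re m\cdot y|\ge\varepsilon\max_a|y_a|
\end{equation}
for every exponent $m$ of $F$. So $F\,d\nu$ decays exponentially, and $G_w$ is holomorphic on the set of positive parameters.

For $w=\omega_i$ and the unit vector $v=\delta_i$, the two spaces are spanned by $1$ and by $e^{2\pi\ii mx}$, with $|\re m|<\frac12$ and $e^{2\pi\ii m}=-z_i$. The Mellin--Barnes formula for the binomial series gives
\begin{equation}\label{barnes}
 \langle e^{2\pi\ii mx},1\rangle=\Gamma(\alpha+\beta)\,(-z_i)^\beta(1-z_i)^{-\alpha-\beta}.
\end{equation}

\subsection{Integral formulas for the canonical solutions}

Let $\Psi_\pm$ and $C$ be the canonical solutions and the connection matrix for $A=R^t$, acting on $P(w')^*\otimes P(w'')^*$.

\begin{proposition}\label{sol}
For positive parameters, large $u\in\ii\RR$ and $w=w'(u)+w''$,
\[
 (m_+\sigma)^t\,G_w\,\wh m_+=\Psi_+(u)(G_{w'}\otimes G_{w''}),\qquad
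 (m_+\sigma)^t\,G_w\,\wh m_-\sigma=\Psi_-(u)(G_{w'}\otimes G_{w''}).
\]
In particular $C(u)(G_{w'}\otimes G_{w''})=(G_{w'}\otimes G_{w''})\wh R(u)$.
\end{proposition}

\begin{proof}
Call the left-hand sides $Y_+(u)$ and $Y_-(u)$. They are defined for all $u\in\ii\RR$, and $Y_+=Y_-\wh R$. We check the hypotheses of Proposition \ref{birk}(b).

\emph{Asymptotics.} For symmetric $g$, all terms of a trigonometric shuffle product contribute equally to the pairing with $g$. Since $\Gamma(\lambda)[\lambda]=1/\Gamma(1-\lambda)$, we obtain
\begin{equation}\label{first}
 \langle\wh m_\pm(F'\otimes F''),g\rangle=\iint\frac{\Gamma(\cN_\pm)}{\Gamma(1-\cN_\mp)}\;g(x'+u,x'')\;F'd\nu'\;F''d\nu''.
\end{equation}
The kernel is a product of linear factors $\pm u+\xi$ and of ratios $\Gamma(\pm u+\xi+\lambda)/\Gamma(\pm u+\xi+1-\lambda')$. Here $\xi\in\ii\RR$ is linear in $(x',x'')$, and $\lambda,\lambda'$ are among the parameters.

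For small $\delta>0$ and $\pm\re u>-\delta$, each ratio is holomorphic and bounded by a constant times $(1+|{\pm u}+\xi|)^{\re(\lambda+\lambda')-1}$. We also have $(1+|u+\xi|)^k\le(1+|u|)^k(1+|\xi|)^{|k|}$ for all real $k$. Thus the kernel is at most $(1+|u|)^{\re\gamma-N}$ times a polynomial in $|x'|+|x''|$. This justifies the termwise integration and shows that $Y_\pm$ is holomorphic for $\pm\re u>-\delta$.

For fixed $x',x''$ the kernel is asymptotic to $(\pm u)^{\gamma-N}$. Take $g=m_+\sigma(f'\otimes f'')$. By Proposition \ref{deg}(b), $u^{-N}g(x'+u,x'')$ is a polynomial in $1/u,x',x''$. Its limit is $f'f''$ if $f'$ and $F'$ have the same dimension vector, and is zero otherwise. Dominated convergence now gives
\[
 Y_\pm(u)(\pm u)^{-\gamma}\longrightarrow G_{w'}\otimes G_{w''}\qquad(u\to\infty,\ \pm\re u\ge0).
\]

\emph{The difference equation.} Let $f=f'\otimes f''$ have bidegree $(v',v'')$, let $F$ have bidegree $(d',d'')$, and put $\mathbf F_u=\wh m_+(u)F$. This time we expand the rational shuffle product. For $u\in\ii\RR$,
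\begin{align}
 \langle\mathbf F_u,m_+f\rangle&=\iint\Gamma(\cN_+)\,\Gamma(\cN_-+1)\;\mathbf F_u(x'+u,x'')\;f'd\nu'\,f''d\nu'',\label{sec1}\\
 \langle\mathbf F_u,m_-f\rangle&=\iint\Gamma(\cN_++1)\,\Gamma(\cN_-)\;\mathbf F_u(x'+u,x'')\;f'd\nu'\,f''d\nu''.\label{sec2}
\end{align}
The integrand of \eqref{sec1} has no poles for $-\delta<\re u<1+\delta$. By \eqref{decay} for the framing $w$, the integral converges locally uniformly there. So it gives the analytic continuation of the left-hand side to this strip.

Replacing $u$ by $u+1$ turns the gamma factors of \eqref{sec1} into those of \eqref{sec2}. By \eqref{quasi} and \eqref{per}, for $A$ of dimension vector $v'$,
\[
 \mathbf F_{u+1}(x'+u+1,x'')=(-1)^{\eta(A)+v\cdot w'}z^{v'-d'}\,\mathbf F_u(x'+u,x''),
\]
and $\eta(A)+v\cdot w'\equiv N(A)$ modulo $2$. Therefore
\[
 (Y_+(u+1)F)(f)=z^{v'-d'}\langle\mathbf F_u,m_-f\rangle=z^{v'-d'}\,(Y_+(u)F)(R(u)f),
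\]
which is \eqref{qkz}.

This equation continues $Y_+$ meromorphically to $\CC$. The identity $Y_-=Y_+\wh R^{-1}$ then holds throughout $\re u<\delta$, and by \eqref{per} $Y_-$ is also a solution.
\end{proof}

\subsection{Continuation of the inverse}

\begin{theorem}\label{entire}
For positive parameters $G_w$ is bijective. Its inverse extends to a graded map $\iota_w:P(w)^*\to\wh P(w)$ which is an entire function of $t,\alpha,\beta$. For all values of the parameters,
\begin{align}
 (\iota_{w'}\otimes\iota_{w''})\,C(u)&=\wh R(u)\,(\iota_{w'}\otimes\iota_{w''}),\label{inter}\\
 \iota_{w'(u)+w''}&=\wh m_+\,(\iota_{w'}\otimes\iota_{w''})\,\Psi_+(u)^{-1}(m_+\sigma)^t.\label{tensor}
\end{align}
\end{theorem}

\begin{proof}
The first two claims are trivial for $v=0$, and follow from \eqref{barnes} for $(v,w)=(\delta_i,\omega_i)$. We treat the remaining cases by induction on $|v|$, for all framings at once. Use the auxiliary framings $\omega_i$ with $\alpha=\beta=\frac14$.

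For $\phi\in P(v,w)^*$, apply $\iota_{\omega_i}\otimes\iota_w$ to the inner components of $C(u)(1\otimes\phi)$, and call the result $\Theta'(\phi)$. This involves only maps that have already been constructed. For positive parameters, Proposition \ref{sol} gives
\[
 \Theta'\,G_w=\Theta .
\]
So $G_w$ is injective by Proposition \ref{prim}, and bijective by Proposition \ref{iso}.

Fix a large open ball in the space of parameters. There is $\rho$ such that $\Theta$ and $\Theta'$ are holomorphic on the ball for each $u\in\ii[\rho,\infty)$. At every point of the ball $\Theta$ is injective, and remains so when $u$ is restricted to a suitable finite subset of this half-line. Hence every point has a connected neighbourhood on which $\Theta$ has a holomorphic left inverse $L$.

Consider the set of points near which $\Theta\iota=\Theta'$ has a holomorphic solution $\iota$. It is open, and contains the positive parameters in the ball. It is also closed: near a limit point, $\Theta L\Theta'-\Theta'$ is holomorphic and vanishes on a nonempty open set. So it is the whole ball. The local solutions are unique, so they glue to the required $\iota_w$.

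Equations \eqref{inter} and \eqref{tensor} hold for positive parameters and large $u\in\ii\RR$ by Proposition \ref{sol}. They follow in general by analytic continuation, first in the parameters and then in $u$.
\end{proof}

\section{Monodromy for Nakajima varieties}\label{s5}

\subsection{Weight functions of geometric classes}

We return to the quiver $Q$ of Section \ref{s2}, and apply the last two sections to its triple. The triple has the arrows $e$ of $Q$ with parameters $t_e$, their opposites with parameters $\hbar-t_e$, and a new loop at each vertex with parameter $-\hbar$. The framing pairs are $(\hbar/2-\zeta_{i,k},\ \hbar/2+\zeta_{i,k})$. Then $N(A)=\rk N_++2\,v'\cdot v''$, and the operators $\sigma$ and $\gamma$ are those of Section \ref{stab}.

The non-abelian stable envelope of Aganagic and Okounkov \cite{AO17} extends a class $\theta$ on $\cM(v,w)$ to a class on the stack $[T^*\Rep(v,w)/GL_v]$ supported on $\mu^{-1}(0)$. Such a class is a symmetric polynomial, or exponential sum, in the Chern roots $x_a$ of the $V_i$. We normalise it so that its restriction to $\cM(v,w)$ is $e(\hbar+\mathfrak g)\theta$, respectively $\wh e(\hbar+\mathfrak g)\theta$. Here $\hbar+\mathfrak g$ is the target of the moment map.

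The next result is known. The compatibility with products is the main theorem of \cite{Bot23} in cohomology; see also \cite[Proposition 9.9]{BD23}. In both cohomology and K-theory it is \cite[Theorems 1.2 and 1.4, Proposition 9.13]{COZZ25}.

\begin{proposition}\label{wf}
The non-abelian stable envelopes are maps $\psi:H(v,w)\to P(v,w)$ and $\wh\psi:K(v,w)\to\wh P(v,w)$. On the stable locus of the stack they are given, up to the normalising constant, by push-forward from $\cM(v,w)$. They satisfy
\[
 \psi\,S_\pm=m_\pm(\psi\otimes\psi),\qquad \wh\psi\,\wh S_\pm=\wh m_\pm(\wh\psi\otimes\wh\psi).
\]
\end{proposition}

To match conventions, note that $\eta(A)$ is the dimension of the part of $T^*\Rep$ on which the cocharacter $1_A$ acts with positive weight. So \eqref{window} is the degree bound satisfied by non-abelian stable envelopes. The Hall product has the shuffle kernel
\[
 e(T^*\Rep_\mp)\,e(\hbar+\mathfrak g_\pm)/e(\mathfrak g_\mp)=(-1)^{v'\cdot v''}e(\cN_\mp),
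\]
which accounts for the sign in Section \ref{stab}. In K-theory, the twist by half the determinant of a polarisation replaces Euler classes by $\wh e$. It also centres all windows, so that a single slope serves for a product and for its factors.

For generic parameters $\psi$ and $\wh\psi$ are injective. Indeed, the stable locus of the stack is a smooth variety with proper $T$-fixed locus. By the projection formula, $\psi(\theta)$ determines the localised pairings of $\theta$ with all tautological classes, and these determine $\theta$. The same applies to $\wh\psi$.

We therefore regard $H(w)$ and $K(w)$ as subspaces of $P(w)$ and $\wh P(w)$. By Proposition \ref{wf}, the $R$-matrices \eqref{Rgeo} are the restrictions of the $R$-matrices \eqref{Rsh}.

\subsection{The connection matrix}

\begin{theorem}\label{main}
Let $Q$ be any finite quiver, and let $s$ satisfy \eqref{gen}. For generic equivariant parameters there are graded isomorphisms $\cG_w:K(w)\to H(w)^*$ with the following property. For all generic framings $w',w''$, the qKZ equation
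\[
 \Psi(u+1)=Z\,R(u)^t\,\Psi(u)\,Z^{-1}\qquad\text{on }H(w')^*\otimes H(w'')^*
\]
has connection matrix
\begin{equation}\label{KD}
 C(u)=(\cG_{w'}\otimes\cG_{w''})\,\wh R(u)\,(\cG_{w'}\otimes\cG_{w''})^{-1}.
\end{equation}
Moreover, for generic $u$,
\begin{equation}\label{KD2}
 \Psi_+(u)\,(\cG_{w'}\otimes\cG_{w''})=(S_+\sigma)^t\,\cG_{w'(u)+w''}\,\wh S_+ .
\end{equation}
\end{theorem}

\begin{proof}
Let $H(w)^\perp\subset P(w)^*$ be the annihilator of $H(w)$, and let
\[
 \pi:P(w')^*\otimes P(w'')^*\to H(w')^*\otimes H(w'')^*
\]
be the restriction map. It intertwines the two operators $R^t$. By Proposition \ref{birk}(b), applied to $\pi\Psi_\pm$, it intertwines the canonical solutions and hence the connection matrices. In particular $C(u)$ preserves $\ker\pi=H^\perp\otimes P^*+P^*\otimes H^\perp$.

We claim that $\iota_w$ kills $H(w)^\perp$ and that its image contains $K(w)$. We prove both claims by induction on $|v|$, simultaneously for $w$ and for the auxiliary framings $\omega_i$. These now have $\alpha=\beta=\hbar/2$. Proposition \ref{prim} applies, since $\hbar\notin\ZZ$.

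\emph{The kernel.} The variety $\cM(\delta_i,w)$ is the product of $T^*\mathbb P^{w_i-1}$ with an affine space, and $\dim P(\delta_i,w)=w_i$. So $H(v,w)^\perp=0$ for $|v|\le1$.

Let $|v|\ge2$ and $\phi\in H(v,w)^\perp$. Then $C(u)(1\otimes\phi)\in\ker\pi$. By induction, its inner components are killed by $\iota_{\omega_i}\otimes\iota_w$. By \eqref{inter} this says that $\Theta(\iota_w\phi)=0$. Hence $\iota_w\phi=0$.

\emph{The image.} By \eqref{barnes} the claim holds for $(v,w)=(\delta_i,\omega_i)$. For other $(v,w)$ with $v\neq0$, consider the vectors
\[
 \wh R(u)\theta,\qquad \theta\in K(d,\omega_i)\otimes K(v-d,w),
\]
with $d$ inner, $i\in I$ and $u\in\ii\RR$ large. Let $L\subset K(v,w)$ be the span of their components of bidegree $(0,v)$. By induction $\theta$ lies in $\im\iota_{\omega_i}\otimes\im\iota_w$, and by \eqref{inter} this subspace is stable under $\wh R(u)$. So $L\subset\im\iota_w$.

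It remains to see that $L=K(v,w)$. By \eqref{dual}, the adjoint of $\sigma\wh R=\wh S_-^{-1}\wh S_+$ is $\sigma\wh R^\vee$, where $\wh R^\vee$ is the $R$-matrix for $-s$. If $\theta^\vee\in K^\vee(v,w)$ is orthogonal to $L$, then all inner components of $\wh R^\vee(u)(1\otimes\theta^\vee)$ vanish. Proposition \ref{prim} for $-s$ gives $\theta^\vee=0$. The pairing is perfect, so $L=K(v,w)$.

\emph{Conclusion.} The map $\iota_w$ factors through $H(v,w)^*$, and its image contains $K(v,w)$. These two spaces have the same dimension. So $\iota_w$ induces an isomorphism $H(v,w)^*\to K(v,w)$, and we let $\cG_w$ be its inverse. Equations \eqref{KD} and \eqref{KD2} are now \eqref{inter} and \eqref{tensor}, combined with Proposition \ref{wf}.
\end{proof}

For the quiver with one vertex and one loop, $\cM(v,w)$ is the moduli space of framed torsion-free sheaves of rank $w$ on $\mathbb P^2$. The theorem then computes the monodromy for the instanton $R$-matrix of the affine Yangian of $\mathfrak{gl}_1$, in every rank and at every instanton number.

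\begin{remark*}
As a check, take one vertex, no arrows, $w'=w''=1$ with $\zeta=0$, and $v=1$. With $m$ as in \eqref{barnes},
\[
 R(u)=\frac1{u-\hbar}\begin{pmatrix}u&\hbar\\ \hbar&u\end{pmatrix},\qquad
 \wh R(u)=\frac1{[u+\hbar]}\begin{pmatrix}[u]&-e^{2\pi\ii mu}[\hbar]\\ -e^{-2\pi\ii mu}[\hbar]&[u]\end{pmatrix}.
\]
Solving the scalar equation for the determinant gives $\det\Psi_+=\Gamma(u+\hbar)/\Gamma(u-\hbar)$ and $\det\Psi_-=\Gamma(1-u+\hbar)/\Gamma(1-u-\hbar)$. Their ratio is $[u-\hbar]/[u+\hbar]=\det\wh R(u)$.
\end{remark*}

\subsection{Several tensor factors}

Let $w=w_1+\dots+w_n$ be generic, the spectral parameters being absorbed in the framings. For an ordering $\mathfrak c$ of the summands, form the iterated stable envelope
\[
 \wh S_{\mathfrak c}=\wh S_+\circ(1\otimes\wh S_+)\circ\cdots\ :\ \bigotimes_kK(w_k)\to K(w).
\]
Let $\Xi_{\mathfrak c}:\bigotimes_kH(w_k)^*\to H(w)^*$ be the same composite of the maps $((S_+\sigma)^t)^{-1}\Psi_+$. This is the asymptotic solution obtained by sending the spectral parameters to $+\infty$ one after another, in the order $\mathfrak c$. It is built from cohomological data alone.

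\begin{corollary}
Put $\cG=\bigotimes_k\cG_{w_k}$. For any two orderings, $\Xi_{\mathfrak c}^{-1}\,\Xi_{\mathfrak c'}=\cG\,\wh S_{\mathfrak c}^{-1}\wh S_{\mathfrak c'}\,\cG^{-1}$.
\end{corollary}

\begin{proof}
Applying \eqref{KD2} repeatedly gives $\Xi_{\mathfrak c}\,\cG=\cG_w\wh S_{\mathfrak c}$, and $\cG_w$ does not depend on $\mathfrak c$.
\end{proof}

\appendix
\section{Construction of the canonical solutions}\label{app}

We prove Proposition \ref{birk} by the classical Borel--Laplace method.

(a) Since $z^d\neq z^{d'}$ for $d\ne d'$, there is a block off-diagonal $h$ with $r+h-Z^{-1}hZ=\gamma$. The substitution $\Psi=(1+h/u)\,E(u)\,(\pm u)^\gamma$ turns \eqref{qkz} into
\[
 Z^{-1}E(u+1)Z-E(u)=u^{-1}\big(\gamma E(u)-E(u)\gamma\big)+B(u)E(u),
\]
where $B(u)=\sum_{k\ge2}B_ku^{-k}$ is a convergent series of linear operators on $\End V$. Its Borel transform $b(\tau)=\sum B_k\tau^{k-1}/(k-1)!$ satisfies $\|b(\tau)\|\le M|\tau|e^{M|\tau|}$ for some $M$.

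We look for $E(u)=1+\int_0^\infty e^{-u\tau}\xi(\tau)\,d\tau$, integrating along a ray. It suffices to solve
\[
 e^{-\tau}Z^{-1}\xi(\tau)Z-\xi(\tau)=b(\tau)1+\int_0^\tau\big(\gamma\xi(\tau')-\xi(\tau')\gamma+b(\tau-\tau')\xi(\tau')\big)\,d\tau' .
\]
On the block $(d,d')$ the left-hand side is multiplication by $e^{-\tau}z^{d'-d}-1$. Consider the two sectors $|\arg(\pm\tau)|\le\vartheta$, with $\vartheta$ small. For $d\ne d'$ this scalar is bounded away from zero there, because $z^{d'-d}\notin\RR_{>0}$. For $d=d'$ its modulus is at least a constant times $\min(1,|\tau|)$, and the commutator with $\gamma$ vanishes on these blocks.

After division we have a Volterra equation whose kernel is bounded by $M'e^{M'|\tau-\tau'|}$ and whose inhomogeneous term is bounded by $M'e^{M'|\tau|}$. Picard iteration gives a solution, holomorphic in each open sector, with $\|\xi(\tau)\|\le M'e^{2M'|\tau|}$.

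Its Laplace transforms along the rays of either sector glue to a function $E_\pm=1+O(1/u)$, holomorphic for $|\arg(\pm u)|\le\frac\pi2+\frac\vartheta2$ and $|u|\ge\rho$. Equation \eqref{qkz} continues $\Psi_\pm$ meromorphically to $\CC$. All the estimates are locally uniform in the parameters, which gives the holomorphic dependence.

(b) The function $D=\Psi_\pm^{-1}Y$ satisfies $D(u+1)=ZD(u)Z^{-1}$. It therefore extends to an entire function, of polynomial growth in vertical strips. An entry $\varphi$ of the block $(d,d')$ has a Fourier expansion $\sum_\nu c_\nu e^{2\pi\ii\nu u}$ over $\nu\in s\cdot(d-d')+\ZZ$, with
\[
 c_\nu=\int_{u_0}^{u_0+1}\varphi(u)e^{-2\pi\ii\nu u}\,du .
\]
Letting $u_0\to\pm\ii\infty$ shows that $c_\nu=0$ unless $\re\nu=0$. By \eqref{gen}, $D$ is constant and graded. It thus commutes with $\gamma$, and $D=\lim Y(u)(\pm u)^{-\gamma}=Y_0$. \qed

\end{document}
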